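\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb,amstext}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage{enumerate}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\hh}{{\mathbb{H}}}
\newcommand{\ee}{{\mathbb{E}}}
\newcommand{\la}{\lambda}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\mm}{\mathcal{M}}
\newcommand{\ii}{\mathcal{I}}
\newcommand{\jj}{\mathcal{J}}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The dimension of boundaries with prescribed mean curvature]{The sharp dimension of minimizing boundaries with prescribed mean curvature in three-dimensional contact sub-Riemannian manifolds}
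\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study finite perimeter sets minimizing the prescribed mean curvature functional in a three-dimensional contact sub-Riemannian manifold, with no assumption on their boundaries. We prove that the Riemannian dimension of the boundary is at most $7/3$ when the curvature is bounded, and at most $3-2/(3-\beta)$ when it is $\beta$-H\"older continuous. These bounds are attained for every $\beta<1$. In particular, minimizers with continuous mean curvature in the first Heisenberg group $\hh^1$ can be fractals.
\end{abstract}

\maketitle

\thispagestyle{empty}

\section{Introduction}

Galli and Ritor\'e \cite{GR} studied the critical points of the functional
\begin{equation}
\label{eq:J}
P(E,B)-\int_{E\cap B}f
\end{equation}
in a three-dimensional contact sub-Riemannian manifold $M$, where $P$ is the sub-Riemannian perimeter. They showed that if $f$ is continuous and $\ptl E$ is a $C^1$ surface, then its characteristic curves are $C^2$. This extended a theorem of Cheng, Hwang and Yang \cite{CHY2} on graphs in the Heisenberg group $\hh^1$. The $C^1$ hypothesis was weakened to a Lipschitz one by Galli \cite{G}, and the sub-Finsler case was treated by Giovannardi and Ritor\'e \cite{GiR}. All these results start from a two-dimensional surface. The direct method, however, only produces sets of finite perimeter \cite{GN}, and one would like to know how far a minimizer can be from satisfying such hypotheses.

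In Euclidean $3$-space nothing is lost by assuming them. By the theory initiated by Massari \cite{Mas}, see also \cite{Mag}, a minimizer with bounded $f$ is bounded by a $C^1$ surface. Much less is known in the sub-Riemannian setting. Minimizers satisfy density estimates \cite{LR}, \cite{KKLS}, so that their boundaries have dimension $3$ for the Carnot--Carath\'eodory distance. By \cite{BRS}, this places their Riemannian dimension between $2$ and $5/2$. The value $5/2$ is reached by an intrinsic regular surface constructed by Kirchheim and Serra Cassano \cite{KS}; see Magnani and Mirmina \cite{MM} for recent results in this direction. The height estimate of Monti and Vittone \cite{MV} and the Lipschitz approximation of Monti and Stefani \cite{MS} hold in $\hh^n$ for $n\ge 2$, and the former fails in $\hh^1$. The area-minimizing surfaces of low regularity found in \cite{P}, \cite{CHY1}, \cite{R} all have dimension $2$.

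\mbox{}

In this paper we find the largest possible dimension of a minimizing boundary for each degree of regularity of $f$. For $0\le\beta\le 1$ we let
\begin{equation}
\label{eq:alpha}
\alpha:=\frac{2}{3-\beta}.
\end{equation}
We shall prove in Theorem~\ref{th:main}
\begin{quotation}
Let $E$ be a set of locally finite perimeter minimizing \eqref{eq:J} in a domain $\Om\subset M$, where $f$ is bounded $(\beta=0)$ or of class $C^{0,\beta}$ $(0<\beta\le 1)$. Then $|E\triangle\varphi_s(E)|\le C|s|^\alpha$ for the flow $\varphi_s$ of any smooth vector field with compact support in $\Om$. Moreover, $\ptl E$ has locally upper Minkowski dimension at most $3-\alpha$.
\end{quotation}
The case $\beta=0$, where the bound is $7/3$, includes all $\Lambda$-minimizers of the perimeter. That such strange exponents are the true ones is the content of Theorem~\ref{th:example}
\begin{quotation}
For every $0\le\beta<1$ there are a continuous function $f$ on $\hh^1$, of class $C^{0,\beta}$ if $\beta>0$, and a minimizer $E$ of \eqref{eq:J} such that $\ptl E$ has Euclidean Hausdorff dimension $3-\alpha$.
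\end{quotation}
Hence Massari's theorem has no counterpart in this setting, and the hypotheses on $\ptl E$ in \cite{GR} and \cite{G} cannot be deduced from minimality. The function $f$ in the examples depends only on the horizontal coordinates, as in \cite{CHY2}, and the horizontal normal of $E$ is continuous. On the other hand, for Lipschitz $f$ the first theorem shows that $E$ has locally finite Riemannian perimeter, see Corollary~\ref{cor:BV}. So Lipschitz continuity is the exact threshold, in the H\"older scale, for minimizers to have finite area in the usual sense. We do not obtain an $\eps$-regularity theorem, and we do not decide whether minimizing boundaries are Lipschitz surfaces when $f$ is smooth.

The proof of Theorem~\ref{th:main} uses neither a parameterization of $\ptl E$ nor a Riemannian approximation. We average $E$ over a family of rapidly oscillating contact transformations. Minimality forces the horizontal normal to be almost constant on certain long and thin boxes. An integral identity, which encodes the non-integrability of the contact distribution, then turns this into a bound on the vertical oscillation of $E$.

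Two ideas come from earlier work. Comparing a set with two opposite perturbations, so that first order terms cancel, is familiar from the $BV$ estimates of Cinti, Serra and Valdinoci \cite{CSV} for nonlocal minimal surfaces. That a corrugation of amplitude $a$ and vertical period $h$ costs a proportion $a^4/h^2$ of the perimeter is the mechanism behind the vertical perimeter inequality of Naor and Young \cite{NY}, although we do not use their results. We also mention that the recent proof of Pansu's conjecture by Chen, Kao and Lien \cite{CKL} contains a bound for the Riemannian area of smooth stable approximations of an isoperimetric set in $\hh^1$. It relies on the second variation formula, which is not available when $\beta<1$.

The paper has four more sections. Section~\ref{sec:prelim} fixes the notation. In Section~\ref{sec:pmc} we define a class of normalized minimizers and prove two elementary estimates for them. Theorem~\ref{th:main} is proven in Section~\ref{sec:main}, and the fractal minimizers are constructed in Section~\ref{sec:example}.

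\section{Preliminaries}
\label{sec:prelim}

\subsection{Contact sub-Riemannian manifolds}

Let $M$ be a smooth $3$-manifold with a contact form $\omega$ and a smooth metric on $\ker\omega$. We extend the metric to a Riemannian one, $g$, for which the Reeb field is a unit normal to $\ker\omega$. Volumes, Hausdorff and Minkowski dimensions, and H\"older classes always refer to $g$. For our local statements any other smooth Riemannian metric would serve. By Darboux's Theorem, every point of $M$ is the origin of a chart with coordinates $p=(z,t)=(x,y,t)$ in which $\omega=dt+x\,dy-y\,dx$.

\subsection{The Heisenberg group}

The group $\hh^1$ is $\rr^3$ with the product
\[
(x,y,t)\cdot(x',y',t')=(x+x',y+y',t+t'+yx'-xy')
\]
and the dilations $\delta_\la(z,t)=(\la z,\la^2t)$. The fields
\[
X=\ptl_x+y\,\ptl_t,\qquad Y=\ptl_y-x\,\ptl_t,\qquad T=\ptl_t
\]
are left-invariant, and the right-invariant fields agreeing with $X$, $Y$ at the origin are $X^R=\ptl_x-y\,\ptl_t$ and $Y^R=\ptl_y+x\,\ptl_t$. Lebesgue measure is bi-invariant. We write $p+sT$ for $p\cdot(0,s)$, and $v_s(p):=v(p+sT)$ for a function $v$. The Euclidean ball of radius $R$ centered at the origin is denoted by $B_R$. The boxes
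\[
Q(a,h):=\{(z,t):|z|<a,\ |t|<h\}
\]
are invariant under $p\mapsto p^{-1}$ and satisfy $Q(a,h)\cdot Q(a',h')\subset Q(a+a',h+h'+aa')$.

\subsection{Perimeter and contact transformations}

The perimeter $P(E,B)$ in an open set $B\subset M$ is the supremum of $\int_E\divv U\,dM$ over the horizontal fields $U$ with compact support in $B$ and $|U|\le 1$. By $\ptl E$ we mean the set of points all of whose neighborhoods meet both $E$ and its complement in positive measure.

In a Darboux chart let $D_hv:=(Xv,Yv)$, in the sense of distributions. If $\chi$ is the characteristic function of a set $E$ of locally finite perimeter, we write
\[
D_h\chi=\nu\,\mu,\qquad \mu:=|D_h\chi|,\qquad |\nu|=1.
\]
Given a field $A(p)$ of positive definite symmetric $2\times2$ matrices, we put
\[
F(p,\xi):=(\xi\cdot A(p)\xi)^{1/2},\qquad P_A(v,B):=\int_BF(p,D_hv).
\]
If $G$ is the matrix of $g$ in the frame $X,Y$ and $dM=J\,dx\,dy\,dt$, then $P(E,B)=P_A(\chi,B)$ with $A=J^2G^{-1}$. We shall use the coarea formula for $P_A$ and the Sobolev inequality $\|v\|_{4/3}\le C\,|D_hv|(\hh^1)$ for compactly supported $v$, see \cite{GN}.

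Let $\Phi$ be a contact diffeomorphism, and $d_h\Phi$ the matrix of its differential on $\ker\omega$ in the frame $X,Y$. The chain rule gives
\begin{equation}
\label{eq:push}
D_h(\chi\circ\Phi^{-1})=\Phi_\#(\nu^\Phi\mu),\qquad \nu^\Phi:=(\Jac\Phi)\,\big((d_h\Phi)^{-1}\big)^{t}\,\nu.
\end{equation}
Finally, for any smooth function $\psi$, the flow of
\begin{equation}
\label{eq:V}
V_\psi:=\psi\,T-\tfrac12(Y\psi)\,X+\tfrac12(X\psi)\,Y
\end{equation}
consists of contact diffeomorphisms.

\section{Minimizers with prescribed mean curvature}
\label{sec:pmc}

Let $\Om\subset M$ be a domain and $E$ a set of locally finite perimeter in $\Om$. We say that $E$ is a \emph{minimizer with prescribed mean curvature $f$} if the value of \eqref{eq:J} at $E$ does not exceed its value at $E'$ whenever $B$ is open and $E\triangle E'\Subset B\Subset\Om$. We say that $E$ is a \emph{$\Lambda$-minimizer} if, for the same $E'$ and $B$,
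\[
P(E,B)\le P(E',B)+\Lambda\,|E\triangle E'|.
\]
A minimizer with bounded prescribed mean curvature is a $\Lambda$-minimizer.

Fix $\beta\in[0,1]$ and $L\ge 1$. We denote by $\mm$ the class of sets $E$ of locally finite perimeter in $B_{10}\subset\hh^1$ with the following property. There is a $C^2$ matrix field $A$ with $L^{-1}\le A\le L$ and $|\nabla A|,|\nabla^2A|\le L$ such that, for the perimeter $P_A$ and Lebesgue measure,
\begin{enumerate}[(a)]
\item if $\beta=0$, the set $E$ is an $L$-minimizer;
\item if $\beta>0$, the set $E$ is a minimizer with prescribed mean curvature $f$, where $|f|\le L$ and $[f]_{C^{0,\beta}}\le L$.
\end{enumerate}
The minimizers considered in Theorem~\ref{th:main} belong to such a class near each point, after taking a Darboux chart and a dilation. Until the end of Section~\ref{sec:main}, the symbols $\lesssim$ and $O(\cdot)$ hide constants depending only on $\beta$ and $L$, and ``small'' has the same dependence.

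By the coarea formula, functions can be used as competitors. If $0\le u\le1$ and $u-\chi$ has compact support in an open set $B\Subset B_{10}$, then
\begin{equation}
\label{eq:min}
P_A(\chi,B)\le P_A(u,B)+
\begin{cases}
L\,\|u-\chi\|_1&\text{for every }\beta,\\
\int f\,(\chi-u)&\text{if }\beta>0.
\end{cases}
\end{equation}

The first lemma is well known, see \cite{LR}, \cite{KKLS}. We include the short argument.

\begin{lemma}
\label{lem:density}
Let $E\in\mm$, $p\in B_9$, and let $\rho$, $\ell$ be small with $\rho^2\le\ell$. Then
\begin{equation}
\label{eq:upper}
\mu(p\cdot Q(\rho,\ell))\lesssim\rho\,\ell.
\end{equation}
If $p\in\ptl E$, then both $E$ and its complement meet $p\cdot Q(\rho,\rho^2)$ in measure $\gtrsim\rho^4$.
\end{lemma}

\begin{proof}
Taking $u=(1-\zeta)\chi$ in \eqref{eq:min}, for a Lipschitz cutoff function $\zeta$, we get
\[
\int\zeta\,d\mu\lesssim\int_E(|D_h\zeta|+\zeta).
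\]
We choose $\zeta$ to be a function of the gauge $(|z|^4+t^2)^{1/4}$ of $p^{-1}q$. This gives \eqref{eq:upper} for $\ell=\rho^2$, and the general case follows by stacking $O(\ell/\rho^2)$ boxes.

Let $V(\rho)$ be the volume of $E$ in the gauge ball of center $p$ and radius $\rho$. The Sobolev inequality for $\zeta\chi$ gives $V(\sigma)^{3/4}\lesssim V(\rho)/(\rho-\sigma)$ for $\sigma<\rho$. Iterating along the radii $(1+2^{-j})\rho/2$, we see that $V(\rho/2)=0$ if $V(\rho)/\rho^4$ is small. This is impossible when $p\in\ptl E$. The complement of $E$ also belongs to $\mm$.
\end{proof}

The quantity to be estimated is the vertical modulus of continuity of the whole class,
\[
m(h):=\sup_{E\in\mm}\ \sup_{|s|\le h}\ \int_{B_2}|\chi_s-\chi|.
\]
It is obviously finite. Taking the supremum over $\mm$ allows us to control a large ball by a smaller one.

\begin{lemma}
\label{lem:move}
Let $E\in\mm$, $C_0\ge1$, and $a^2\le h\le a$, with $a$ small depending also on $C_0$. Let $\Phi$ be a diffeomorphism from $B_7$ into $B_8$, with Jacobian in $[1/2,2]$, such that $p^{-1}\Phi(p)\in Q(C_0a,C_0h)$ for all $p$. Then
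\[
\int_{B_7}|\chi\circ\Phi-\chi|\le C\,(a+m(h)),\qquad C=C(\beta,L,C_0).
\]
\end{lemma}

\begin{proof}
Let $\la=1/200$. For $p_0\in\overline{B}_9$, the affine map $\Psi(p)=p_0\cdot\delta_\la(p)$ is $1$-Lipschitz and sends $B_{10}$ into itself. Hence $\Psi^{-1}(E)\in\mm$, with data $A\circ\Psi$ and $\la f\circ\Psi$. A fixed finite number of the sets $\Psi(B_1)$ cover $B_9$. A vertical translation by $s$ corresponds under $\Psi$ to $\la^{-2}$ successive translations by $s$. So $\int_{B_9}|\chi_s-\chi|\lesssim m(h)$ for $|s|\le h$.

Right translation by $(z,0)$ is the time one flow of a horizontal field of length $|z|$, and $\mu(B_9)\lesssim1$ by \eqref{eq:upper}. Writing $\xi=(z,0)\cdot(0,t)$, we obtain
\begin{equation}
\label{eq:transl}
\int_{B_8}|\chi(p\xi)-\chi(p)|\,dp\le C\,(a+m(h)),\qquad \xi\in Q(2C_0a,3C_0h).
\end{equation}
Now average the inequality $|\chi(\Phi(p))-\chi(p)|\le|\chi(q)-\chi(p)|+|\chi(q)-\chi(\Phi(p))|$ over $q\in p\cdot Q(a,h)$. This box is contained in $\Phi(p)\cdot Q(2C_0a,3C_0h)$. Integrating in $p$, and changing variables in the second term, the claim follows from \eqref{eq:transl}.
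\end{proof}

\section{Main result}
\label{sec:main}

We are ready to state the upper bounds. Recall that $\alpha=2/(3-\beta)$.

\begin{theorem}
\label{th:main}
Let $\Om$ be a domain in a $3$-dimensional contact sub-Riemannian manifold. Assume either that $\beta=0$ and $E$ is a $\Lambda$-minimizer in $\Om$, or that $0<\beta\le1$ and $E$ is a minimizer with prescribed mean curvature $f\in C^{0,\beta}_{loc}(\Om)$. Then:
\begin{enumerate}[(i)]
\item if $\varphi_s$ is the flow of a smooth vector field with compact support in $\Om$, there is $C$ such that $|E\triangle\varphi_s(E)|\le C|s|^\alpha$;
\item for every compact set $K\subset\Om$ there is $C$ such that, for $0<h<1/2$,
\[
\big|\{p\in K:\dist_g(p,\ptl E)<h\}\big|\le C\,h^\alpha\,|\log h|^3.
\]
\end{enumerate}
In particular, $\ptl E\cap K$ has upper Minkowski dimension, and hence Hausdorff dimension, at most $3-\alpha$.
\end{theorem}

\begin{proof}
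By a covering argument it is enough to consider $E\in\mm$ and to prove the estimates in $B_1$. Fix a small $h>0$ and put
\[
a:=h^\alpha,\qquad r:=\frac ha,\qquad \eps:=\frac{a^2}{h}=\frac{h}{r^2},\qquad D:=a^\beta\,(a+m(h)).
\]
Then $a^2\le h\le a\le\eps$, $r\le1$, and $\eps$ is small. The exponent $\alpha$ has been chosen so that
\begin{equation}
\label{eq:scales}
\eps^2=a^{1+\beta}\le D,\qquad r^2a^\beta=a.
\end{equation}
Observe also that $\eps\le a^\beta$.

\medskip
\emph{Step 1. Averaging over contact shears.}
Fix a smooth function $\eta$ with compact support in $B_6$ and equal to $1$ in $B_5$. For $\sigma=(\sigma_1,\sigma_2)$ in the disc of radius $10$, let
\[
\phi_\sigma(x):=h\,\big(\sigma_1\cos(x/r)+\sigma_2\sin(x/r)\big).
\]
Choose $\sigma$ and $\sigma'$ independently and uniformly in this disc, and denote expectation by $\ee$. Let $\Phi_1$ and $\Phi_2$ be the time one flows of the fields \eqref{eq:V} with
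\[
\psi=2\eta\,\phi_\sigma(x)\qquad\text{and}\qquad\psi=-2\eta\,\phi_{\sigma'}(y),
\]
respectively. Changing the sign of the parameter replaces each map by its inverse. We define
\[
\Phi:=\Phi_2\circ\Phi_1,\qquad u:=\ee\,(\chi\circ\Phi^{-1}).
\]

The Euclidean derivatives of order $j\le3$ of $\psi$ are $O(hr^{-j})$. Hence $V=V_\psi$ satisfies $|V|\lesssim a$, $|\nabla V|\lesssim\eps$ and $|\nabla^2V|\lesssim\eps/r$. Since $a/r=\eps$, its flow $\Psi_\la$ satisfies, for $|\la|\le1$,
\[
|\ptl_\la\Psi_\la|\lesssim a,\qquad|\ptl_\la\nabla\Psi_\la|\lesssim\eps,\qquad|\ptl_\la^2\Psi_\la|+|\ptl_\la^2\nabla\Psi_\la|\lesssim\eps^2.
\]
By \eqref{eq:push}, the perimeter in $B_7$ of the image of any set under $\Psi_\la$ is the integral, against the perimeter measure of that set, of a $C^2$ function of $p$, $\nu$, $\Psi_\la(p)$ and $\nabla\Psi_\la(p)$. So its second derivative in $\la$ is at most $O(\eps^2)$ times the perimeter of the set. The first order terms at $\la=\pm1$ cancel. We apply this to $\Phi_1$ and then to $\Phi_2$, and we get
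\begin{equation}
\label{eq:average}
\ee\,P_A(\chi\circ\Phi^{-1},B_7)\le P_A(\chi,B_7)+O(\eps^2).
\end{equation}

The horizontal components of $V$ in the frame $X,Y,T$ are $O(a)$, and the vertical one is $O(h)$. Since $a^2\le h$, Lemma~\ref{lem:move} applies to $\Phi_1^{\pm1}$, $\Phi_2^{\pm1}$ and to any composition of two of these maps. In particular $\|u-\chi\|_1\lesssim a+m(h)$. When $\beta>0$ we also use the identity
\[
\int f\,\big(v\circ\Phi_i+v\circ\Phi_i^{-1}-2v\big)=\int(v\circ\Phi_i-v)\,\big(f-(f\circ\Phi_i)\Jac\Phi_i\big),
\]
which is a change of variables. The last factor is $O(a^\beta+\eps)=O(a^\beta)$. We take $v=\chi$ for $i=1$, and $v=\chi\circ\Phi_1^{-1}$ for $i=2$. In both cases $\|v\circ\Phi_i-v\|_1\lesssim a+m(h)$. Taking expectations and adding, we obtain $|\int f(u-\chi)|\lesssim D$. Thus, for every $\beta$, inequalities \eqref{eq:min} and \eqref{eq:average} give
\begin{equation}
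\label{eq:deficit}
\ee\,P_A(\chi\circ\Phi^{-1},B_7)-P_A(u,B_7)\lesssim D.
\end{equation}

\medskip
\emph{Step 2. The normal is almost constant on boxes.}
We claim that there is a function $e\ge0$ on $B_4$ such that
\begin{equation}
\label{eq:e}
\int_{B_4}e^2\,d\mu\lesssim D,\qquad|\nu(p)-\nu(q)|\le e(p)+e(q)\quad\text{if }p,q\in B_4,\ p^{-1}q\in Q(a,h).
\end{equation}
Write $D_hu=n\,|D_hu|$, where $n$ is a Borel unit vector defined at every point. By \eqref{eq:push} and the homogeneity of $F$, the left hand side of \eqref{eq:deficit} equals
\[
\ee\int_{B_7}\Big\{F\big(\Phi(p),\nu^\Phi(p)\big)-\ptl_\xi F\big(\Phi(p),n(\Phi(p))\big)\cdot\nu^\Phi(p)\Big\}\,d\mu(p).
\]
The norms $F(q,\cdot)$ are induced by uniformly equivalent scalar products. Hence
\[
F(q,\xi)-\ptl_\xi F(q,n)\cdot\xi\gtrsim|\xi|\,\big|\xi/|\xi|-n\big|^2.
\]
As $\nu^\Phi=\nu+O(\eps)$ and $\eps^2\le D$, we conclude that
\begin{equation}
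\label{eq:nun}
\ee\int_{B_7}|\nu(p)-n(\Phi(p))|^2\,d\mu(p)\lesssim D.
\end{equation}

Where $\eta=1$ the flows are explicit:
\[
\Phi_1(p)=p\cdot\big(0,\phi_\sigma'(x),2\phi_\sigma(x)\big),\qquad\Phi_2(p)=p\cdot\big(\phi_{\sigma'}'(y),0,-2\phi_{\sigma'}(y)\big).
\]
For each $x$, the vector $(\phi_\sigma(x)/h,\phi_\sigma'(x)/a)$ is a rotation of $\sigma$. Therefore, for $p\in B_4$, the random point $p^{-1}\Phi(p)$ has the same law as
\[
\big(a\sigma_2',\ a\sigma_2,\ 2h(\sigma_1-\sigma_1')+a^2\sigma_2\sigma_2'\big).
\]
Every point of $Q(2a,3h)$ is obtained, for each $|\sigma_1'|\le1$, with $|\sigma_2|,|\sigma_2'|\le2$ and $|\sigma_1|\le5$. So this law has density $\gtrsim(a^2h)^{-1}$ in $Q(2a,3h)$. We define
\[
e(p):=\frac{1}{|Q(a,h)|}\int_{Q(2a,3h)}|\nu(p)-n(p\xi)|\,d\xi.
\]
The first inequality in \eqref{eq:e} follows from \eqref{eq:nun}. If $p^{-1}q\in Q(a,h)$, then $p\cdot Q(a,h)\subset q\cdot Q(2a,3h)$. The second inequality follows by averaging $|\nu(p)-n|+|\nu(q)-n|$ over $p\cdot Q(a,h)$.

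\medskip
\emph{Step 3. Proof of (i).}
Fix a smooth function $0\le\eta_0\le1$ with compact support in $B_4$ and equal to $1$ in $B_3$. Put
\[
w:=\eta_0\chi,\qquad R(\xi):=\int w(p)\,w(p\xi)\,dp.
\]
The function $R$ is bounded and continuous, and $|R(z,t)-R(0,t)|\lesssim|z|$ since $|D_hw|(\hh^1)\lesssim1$. We claim that if $k$ is smooth and supported in $Q(\rho,\ell)$, with $\rho\le a$ and $\rho^2\le\ell\le h$, then
\begin{equation}
\label{eq:key}
\bigg|\int R\;\ptl_t\big(k+z\cdot\nabla_zk\big)\bigg|\lesssim\|k\|_\infty\,\rho\,\ell\,\sqrt D.
\end{equation}
By Lemma~\ref{lem:identity} below, the integral is one half of
\[
\iint k(p^{-1}q)\,\det\big(D_hw(p),D_hw(q)\big),\qquad D_hw=\eta_0\,\nu\,\mu+\chi\,D_h\eta_0.
\]
Since $|\det(\nu(p),\nu(q))|\le|\nu(p)-\nu(q)|$, the term containing $\mu$ twice is bounded, using \eqref{eq:e} and \eqref{eq:upper}, by a constant times
\[
\|k\|_\infty\,\rho\,\ell\int_{B_4}e\,d\mu\lesssim\|k\|_\infty\,\rho\,\ell\,\sqrt D.
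\]
The other terms are $O(\|k\|_1)=O(\|k\|_\infty\rho^2\ell)$, and $\rho\le a\le\sqrt D$. This proves \eqref{eq:key}.

Take $k=a^{-2}\kappa(z/a)\,\varsigma(t)$, where $\kappa$ is a fixed smooth function supported in the unit disc with $\int\kappa=1$, and $\varsigma$ is smooth and supported in $(-h,h)$, with $|\varsigma|\le1$ and $\int|\varsigma'|\le4$. As $\int(\kappa+z\cdot\nabla\kappa)=-1$, inequality \eqref{eq:key} gives
\[
\bigg|\int R(0,t)\,\varsigma'(t)\,dt\bigg|\lesssim a+r\sqrt D.
\]
For $0<s<h$, we let $\varsigma$ tend to the function equal to $\operatorname{sign}t$ in $(-s,s)$ and to zero elsewhere. We get
\[
\|w_s-w\|_2^2=2R(0,0)-R(0,s)-R(0,-s)\lesssim a+r\sqrt D.
\]
In $B_2$ we have $|w_{\pm s}-w|^2=|\chi_{\pm s}-\chi|$. Taking the supremum over $s$ and over $E\in\mm$, and using \eqref{eq:scales}, we arrive at
\[
m(h)\lesssim a+\sqrt{a\,(a+m(h))}.
\]
Since $m(h)$ is finite,
\begin{equation}
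\label{eq:m}
m(h)\lesssim a=h^\alpha,\qquad\text{and so}\qquad\sqrt D\lesssim\eps=a^2/h.
\end{equation}
If $\varphi_s$ is the flow of a smooth vector field and $|s|=h$, then $p^{-1}\varphi_s(p)\in Q(C_0h,C_0h)$ for some $C_0$ depending on the field. Now (i) follows from Lemma~\ref{lem:move} and \eqref{eq:m}.

\medskip
\emph{Step 4. Proof of (ii).}
Estimate (i) does not detect thin pieces of $E$, and we need to use \eqref{eq:key} at all smaller scales. Fix a smooth function $\omega_1\ge0$ with integral $1$, supported in $Q(1/4,1/8)$ and positive on the closure of $Q(1/8,1/16)$. Let $\omega_a:=a^{-4}\omega_1\circ\delta_{1/a}$ and
\[
v(p):=\int w(p\xi)\,\omega_a(\xi)\,d\xi.
\]
Then $|Tv|\lesssim a^{-2}$, and $\|v-\chi\|_{L^1(B_1)}\lesssim a$ by \eqref{eq:transl} and \eqref{eq:m}. We first prove that
\begin{equation}
\label{eq:fine}
\|v_s-v\|_2^2\lesssim\max\{s,a^2\}\,\frac ah\,|\log h|,\qquad 0<s\le h/8.
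\end{equation}

Let $W(\xi):=\int\omega_a(\zeta)\,\omega_a(\zeta\xi)\,d\zeta$. This function is $O(a^{-4})$ and is supported in $Q(a/2,a^2/2)$. We have
\[
\|v_s-v\|_2^2=\int R\,(2W-W_s-W_{-s})=\int R\,\ptl_tK,
\]
where $K$ is the primitive of $2W-W_s-W_{-s}$ in the variable $t$ that vanishes near $t=-\infty$. It is $O(a^{-2})$ and is supported in $Q(a,\ell)$, with $\ell:=2\max\{s,a^2\}\le h$. For $\la\ge1$ put $K^\la(z,t):=K(\la z,t)$. Then $K^\la+z\cdot\nabla_zK^\la=\ptl_\la(\la K^\la)$. Applying \eqref{eq:key} to $K^\la$, with $\rho=a/\la$, and using \eqref{eq:m}, we get
\[
\bigg|\frac{d}{d\la}\bigg(\la\int R\,\ptl_tK^\la\bigg)\bigg|\lesssim\frac{\ell\,a}{\la\,h}.
\]
On the other hand, $|\la\int R\,\ptl_tK^\la|\lesssim\la\,\|\ptl_tK^\la\|_1\lesssim1/\la$. Integrating from $\la=1$ to $\la=a^{-2}$, and recalling that $a^2\le\ell a/h$, we obtain \eqref{eq:fine}.

Suppose now that $p\in B_1$ is at Euclidean distance less than $h/16$ from a point $q\in\ptl E$. Then $p^{-1}q=(z,t)$, with $|z|<a/16$ and $|t|\le h/8$. For $p':=p+tT$ we have
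\[
q\cdot Q(a/16,a^2/256)\subset p'\cdot Q(a/8,a^2/16).
\]
By Lemma~\ref{lem:density}, there is $c_0=c_0(\beta,L)>0$ such that $c_0\le v(p')\le1-c_0$. Choose an integer $N\lesssim|\log h|$ so that $d:=2^{-N}h/8$ is comparable to $a^2$, and $v$ varies by at most $c_0/2$ on vertical segments of length $d$. Put
\[
v^*:=\max_{|j|\le2^N}|v_{jd}-v|.
\]
Then
\begin{equation}
\label{eq:alternative}
v^*(p)+|v(p)-\chi(p)|\ge c_0/2.
\end{equation}
The segment from $0$ to $jd$ is a union of dyadic intervals, with at most one of each length $2^id$. Hence
\[
v^*\le\sum_{i=0}^N\bigg(\sum_{-2^{N-i}\le l<2^{N-i}}\big|v_{(l+1)2^id}-v_{l2^id}\big|^2\bigg)^{1/2}.
\]
By \eqref{eq:fine}, the square of the $L^2$ norm of each summand is $O(a|\log h|)$. So $\|v^*\|_2^2\lesssim a|\log h|^3$. By Chebyshev's inequality, the set of points of $B_1$ satisfying \eqref{eq:alternative} has measure $O(h^\alpha|\log h|^3)$. This proves (ii).
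\end{proof}

\begin{lemma}
\label{lem:identity}
Let $w$ be a bounded function with compact support in $\hh^1$ such that $D_hw$ is a measure, and let $R(\xi)=\int w(p)\,w(p\xi)\,dp$. For every $k\in C_0^\infty(\hh^1)$,
\[
\iint k(p^{-1}q)\,\big(Xw(p)\,Yw(q)-Yw(p)\,Xw(q)\big)=2\int R\;\ptl_t\big(k+z\cdot\nabla_zk\big).
\]
\end{lemma}

\begin{proof}
When applied to $k(p^{-1}q)$, the fields $X$, $Y$ act on $k$ as $X$, $Y$ in the variable $q$, and as $-X^R$, $-Y^R$ in the variable $p$. After integrating by parts in both variables, the left hand side becomes $\int R\,(Y^RX-X^RY)k$. Finally,
\begin{align*}
Y^RX&=\ptl_x\ptl_y+xy\,\ptl_t^2+\ptl_t\,(1+x\,\ptl_x+y\,\ptl_y),\\
X^RY&=\ptl_x\ptl_y+xy\,\ptl_t^2-\ptl_t\,(1+x\,\ptl_x+y\,\ptl_y).\qedhere
\end{align*}
\end{proof}

Part (i) of Theorem~\ref{th:main}, applied to coordinate vector fields, says that $\chi$ belongs locally to the Besov space $B^\alpha_{1,\infty}$ in any smooth chart. For $\alpha=1$, the same bound on difference quotients characterizes the functions of bounded variation. So we have

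\begin{corollary}
\label{cor:BV}
Under the hypotheses of Theorem~\ref{th:main}, the characteristic function of $E$ belongs to the Riemannian Sobolev space $W^{s,1}_{loc}(\Om)$ for every $0<s<\alpha$. If $f$ is locally Lipschitz, then $E$ has locally finite Riemannian perimeter in $\Om$.
\end{corollary}

\section{Fractal minimizers}
\label{sec:example}

We now show that the exponent $\alpha$ cannot be improved. The source of the examples is the lack of uniqueness for planar curves of given continuous curvature. Our boundary will be a stack of horizontal lifts of such curves, which separate and merge again at all scales.

\begin{theorem}
\label{th:example}
Let $0\le\beta<1$. There exist a bounded continuous function $f=f(x,y)$, of class $C^{0,\beta}$ if $\beta>0$, and a minimizer $E\subset\hh^1$ with prescribed mean curvature $f$ in the whole of $\hh^1$, with the following properties:
\begin{enumerate}[(i)]
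\item $\ptl E$ is an entire intrinsic graph with continuous horizontal normal;
\item $\ptl E$ has Euclidean Hausdorff dimension $3-\alpha$;
\item the estimate in Theorem~\ref{th:main}(i) fails for every exponent larger than $\alpha$. In particular, $E$ does not have locally finite Euclidean perimeter.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the coordinates $(x,y,s)$, where $s=(t+xy)/2$, so that $X=\ptl_x+y\,\ptl_s$ and $Y=\ptl_y$. Constants may depend on $\beta$. For $k\ge1$ let
\[
r_k:=2^{-k^2},\qquad a_k:=\frac1k\,r_k^{2/(1-\beta)},\qquad h_k:=8a_kr_k,\qquad n_k:=\Big\lfloor\frac{a_k}{8a_{k+1}}\Big\rfloor.
\]
Then $a_k\le r_k$, $a_{k+1}\le a_k/64$, and $a_k=h_k^{\alpha+o(1)}$. For each of the sequences $r_k$, $a_k$, $h_k$, the logarithm is of order $k^2$, and the ratio of the logarithms of two consecutive terms tends to $1$.

\medskip
\emph{Step 1. A planar field of directions.}
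Fix an integer $q\ge3$ with $q(1-\beta)\ge2$. Let $b:\rr\to[0,1]$ vanish outside $(0,1)$, be smooth and positive in $(0,1)$, be equal to $1$ in $[1/4,3/4]$, and be equal to $\delta(x)^q$ near the ends of $(0,1)$, where $\delta(x):=\min\{x,1-x\}$. Let $\zeta$ be a smooth odd function supported in $[-2,2]$, with $\zeta(c)=c$ for $|c|\le1$. We define
\[
\Theta(x,y):=b'(x)\,\zeta\big(y/b(x)\big)\quad\text{if }0<x<1,\qquad\Theta(x,y):=0\quad\text{otherwise}.
\]
This function is odd in $y$, vanishes for $1/4\le x\le3/4$, and is smooth except at $(0,0)$ and $(1,0)$. The curves $y=c\,b(x)$, $|c|\le1$, solve $y'=\Theta(x,y)$. With $c=y/b$ we have
\[
G:=\Theta_x+\Theta\,\Theta_y=b''\zeta(c)+\frac{(b')^2}{b}\,\zeta'(c)\,\big(\zeta(c)-c\big).
\]
Hence $|\Theta|+|G|\le C\delta^{q-2}$ and $|\nabla\Theta|+|\nabla G|\le C\delta^{-2}$ for $0<x<1$. Since $(q-2)(1-\beta)\ge2\beta$, interpolating between these bounds shows that $\Theta$ and $G$ are continuous and of class $C^{0,\beta}$.

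The \emph{children} of an interval $I$ of length $r_k$ are the $4^k$ intervals of length $r_{k+1}$ into which its middle half is divided. We give them alternating signs. Let $\ii_1$ consist of $[0,1/2]$ and $[1/2,1]$, with opposite signs, and let $\ii_{k+1}$ consist of the children of the intervals of $\ii_k$. We denote by $x_I$ the left end of $I$ and by $\sigma_I=\pm1$ its sign.

We define functions $\theta^k$ by iterating the formula
\[
\theta^k(x,y)=\frac{a_k}{r_k}\,\Theta\Big(\frac x{r_k},\frac y{a_k}\Big)+\sum_{I}\sum_{|d|\le n_k}\theta^{k+1}(x-x_I,\,y-8d\,a_{k+1}),
\]
where $I$ runs over the children of $[0,r_k]$, and we put
\[
\theta(x,y):=\theta^1(x,y)+\theta^1(x-1/2,y).
\]
Each $\theta^k$ is odd in $y$ and supported in $[0,r_k]\times[-2a_k,2a_k]$. The function $\theta$ is a sum of rescaled translates of $\Theta$, no two of which are nonzero at the same point. Their sizes tend to zero, so $\theta$ is bounded and continuous. Consider the unit vector field
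\[
N:=\frac{(-\theta,1)}{(1+\theta^2)^{1/2}}.
\]
A copy $\vartheta$ of $\Theta$ of level $k$ contributes to the distributional divergence of $N$ the function $-(\vartheta_x+\vartheta\vartheta_y)(1+\vartheta^2)^{-3/2}$, where $\vartheta_x+\vartheta\vartheta_y$ is a rescaled translate of $a_kr_k^{-2}G$. This contribution is continuous and bounded by $Ca_k/r_k^2\le C/k$. Its $C^{0,\beta}$ seminorm is at most $Ca_k^{1-\beta}/r_k^2\le C$. As no two contributions are nonzero at the same point,
\[
f:=\divv N
\]
is bounded, continuous and of class $C^{0,\beta}$.

\medskip
\emph{Step 2. A path of integral curves.}
For $0\le d\le n_k$, the functions
\[
\ga_{k,d}(x):=8d\,a_{k+1}\,b(x/r_k)
\]
solve $y'=\theta^k(x,y)$ in $[0,r_k]$. Indeed, on the middle half of the interval they are constant, and $\theta^{k+1}(\cdot,0)=0$. They are ordered and lie between $0$ and $a_k$.

By Lemma~\ref{lem:chain} below, there is a continuous path $\tau\mapsto\Ga_k(\tau)$, $0\le\tau\le h_k$, of solutions of the same equation with the following behavior. It increases from $\ga_{k,0}=0$ to $\ga_{k,n_k}$, making a pause at each $\ga_{k,d}$ with $d\ge1$, and then decreases back to $0$. While it moves, its integral over $[0,r_k]$ changes with speed $1/2$. The motion takes a time at most $4a_kr_k=h_k/2$, and the remaining time is divided equally among the $n_k$ pauses. Each $\Ga_k(\tau)$ vanishes at $x=0$ and $x=r_k$. We extend $\Ga_k$ by zero in both variables.

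Inside each pause we choose $m_k:=\lfloor h_k/(2n_kh_{k+1})\rfloor\ge1$ non-overlapping intervals of length $h_{k+1}$. Thus
\begin{equation}
\label{eq:count}
n_km_k\ge\frac{h_k}{4h_{k+1}}.
\end{equation}
Let $\jj_1:=\{[0,h_1]\}$. Let $\jj_{k+1}$ consist of the translates of the chosen intervals by the left ends $\tau_J$ of the intervals $J\in\jj_k$. We define
\begin{equation}
\label{eq:gamma}
\ga(x,\tau):=\sum_{k\ge1}\ \sum_{J\in\jj_k}\ \sum_{I\in\ii_k}\sigma_I\,\Ga_k(\tau-\tau_J)(x-x_I).
\end{equation}
The $k$-th term is bounded by $a_k$, so $\ga$ is continuous.

For each $\tau$, all partial sums of \eqref{eq:gamma} solve $y'=\theta(x,y)$. To check this by induction, let $\tau\in J\in\jj_k$ and $I\in\ii_k$. All the paths of lower level are at a pause. So the sum of the first $k-1$ terms is a constant $y_0$ on $I$, and
\[
\theta(x,y)=\theta^k(x-x_I,y-y_0)\quad\text{in }I\times[y_0-2a_k,y_0+2a_k].
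\]
Since $\theta^k$ is odd in $y$, adding the $k$-th term replaces this constant by another solution with the same end values. Passing to the limit, we get $\ga_x=\theta(x,\ga)$.

Now put
\[
S(x,\tau):=\tau+\int_0^x\ga(x',\tau)\,dx'.
\]
Given a partial sum of \eqref{eq:gamma}, the $\tau$-axis splits into finitely many intervals on each of which at most one path $\Ga_k$ is moving, and it moves monotonically. The intervals of $\ii_k$ come in adjacent pairs with opposite signs. So the integral from $0$ to $x$ changes at most as fast as the integral of $\Ga_k$ over $[0,r_k]$. It follows that
\begin{equation}
\label{eq:bilip}
\tfrac12(\tau'-\tau)\le S(x,\tau')-S(x,\tau)\le\tfrac32(\tau'-\tau),\qquad\tau<\tau'.
\end{equation}
Hence the relation $u(x,S(x,\tau))=\ga(x,\tau)$ defines a continuous function $u$ on $\rr^2$. We let
\[
E:=\{(x,y,s):y<u(x,s)\}.
\]
Its boundary is the intrinsic graph of $u$.

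\medskip
\emph{Step 3. Minimality.}
Let $S^j$ be a sequence of mollifications of $S$ in the variable $\tau$. They satisfy \eqref{eq:bilip}, and they define in the same way $C^1$ functions $u^j$ and sets $E^j$, with $u^j\to u$ locally uniformly. Differentiating $u^j(x,S^j)=S^j_x$ we find
\[
(u^j_x+u^ju^j_s)(x,S^j)=S^j_{xx},
\]
and $S^j_{xx}\to\theta(x,\ga)$ locally uniformly. The measure $-D_h\chi_{E^j}$ is, up to a fixed positive factor, the image on the graph of $u^j$ of $(-u^j_x-u^ju^j_s,1)\,dx\,ds$. Letting $j\to\infty$, we see that $E$ has locally finite perimeter and that
\[
-D_h\chi_E=N\,|D_h\chi_E|.
\]
This proves (i).

We regard $N$ as a horizontal vector field on $\hh^1$, independent of $s$. Its divergence is $f$. If $E\triangle E'\Subset B$, mollifying $N$ in the variables $(x,y)$ and integrating by parts gives
\[
\int f\,(\chi_{E'}-\chi_E)=-\int_BN\cdot D_h\chi_{E'}+\int_BN\cdot D_h\chi_E\le P(E',B)-P(E,B).
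\]
So $E$ is a minimizer with prescribed mean curvature $f$.

\medskip
\emph{Step 4. Dimension.}
Let $K$ be the Cantor set obtained by keeping, at each level, only the intervals of $\ii_k$ which have positive sign together with all their ancestors. Let $K':=\bigcap_k\bigcup\jj_k$. We give $K$ and $K'$ the probability measures $\pi$ and $\pi'$ that assign the same mass to all their intervals of a given level. These masses are at most $C^kr_k$ and, by \eqref{eq:count}, at most $C^kh_k$, respectively. In particular, an interval of length $2\rho$ has $\pi$-measure at most $\rho^{1-o(1)}$ as $\rho\to0$.

A point $\tau\in K'$ determines at each level $k$ the number $d_k\in\{1,\dots,n_k\}$ of the pause containing it. Under $\pi'$ these digits are independent and uniformly distributed. For $x\in K$,
\[
\ga(x,\tau)=y(\tau):=\sum_k8d_k\,a_{k+1}.
\]
If the digits of $\tau$ and $\tau'$ differ for the first time at level $i$, then
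\begin{equation}
\label{eq:digits}
|y(\tau)-y(\tau')|\ge8a_{i+1}-\sum_{l>i}a_l\ge6a_{i+1}.
\end{equation}

Consider the image of $\pi\times\pi'$ under $(x,\tau)\mapsto(x,y(\tau),S(x,\tau))\in\ptl E$, and a ball of small radius $\rho$. Choose $j$ and $k$ so that $h_{j+1}\le\rho<h_j$ and $a_{k+1}\le\rho<a_k$. Then $j\le k$. In the preimage of the ball, $x$ lies in an interval of length $2\rho$. For each such $x$, by \eqref{eq:bilip}, $\tau$ lies in an interval of length $4\rho$, which meets at most six intervals of $\jj_j$. By \eqref{eq:digits}, the digits $d_1,\dots,d_{k-1}$ are determined. So the mass of the ball is at most
\[
\rho^{1-o(1)}\cdot6\,C^jh_j\prod_{i=j}^{k-1}\frac1{n_i}\le\rho^{1-o(1)}\,C^k\,\frac{h_j\,a_k}{a_j}=\rho^{3-\alpha-o(1)}.
\]
By the mass distribution principle \cite[Ch.~4]{F}, the Hausdorff dimension of $\ptl E$ is at least $3-\alpha$. The opposite inequality is given by Theorem~\ref{th:main}. This proves (ii).

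To prove (iii), let $k$ be large, let $x$ be in the middle half of an interval of $\ii_k$, and let $J\in\jj_k$. If $\tau,\tau'\in J$ belong to pauses with numbers $d\le n_k/3$ and $d'\ge2n_k/3$, then
\[
|\ga(x,\tau)-\ga(x,\tau')|\ge(8n_k/3-4)\,a_{k+1}\ge a_k/4.
\]
Such pairs fill a fixed proportion of $J\times J$, and the total lengths of $\ii_k$ and $\jj_k$ are at least $C^{-k}$. Using \eqref{eq:bilip} to change variables, we obtain
\[
\frac1{h_k}\int_{-2h_k}^{2h_k}\iint|u(x,s+\la)-u(x,s)|\,dx\,ds\,d\la\ge C^{-k}a_k=h_k^{\alpha+o(1)}.
\]
The inner integral is a constant multiple of the volume of the symmetric difference between $E$ and a vertical translate of $E$. Since $u$ has compact support, this translate is the image of $E$ under the flow of a fixed compactly supported vector field. This proves (iii).
\end{proof}

The last lemma is a form of the monotone selection of characteristics used for continuous solutions of balance laws by Bigolin, Caravenna and Serra Cassano \cite{BCS} and by Alberti, Bianchini and Caravenna \cite{ABC}.

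\begin{lemma}
\label{lem:chain}
Let $\theta$ be bounded and continuous, and let $\ga_0\le\ga_1$ be solutions of $y'=\theta(x,y)$ in a compact interval $I$. Then $\ga_0$ and $\ga_1$ can be joined by an increasing path of solutions, continuous in the uniform norm and parameterized by the value of $\int_I\ga$.
\end{lemma}

\begin{proof}
The solutions between $\ga_0$ and $\ga_1$ form a compact set by the Arzel\`a--Ascoli Theorem. Let $\mathcal C$ be a maximal totally ordered subset. It is closed and contains $\ga_0$ and $\ga_1$, and the map $\ga\mapsto\int_I\ga$ is continuous and injective on it. So it is enough to show that the image of this map is an interval.

If it were not, there would be distinct elements $\ga\le\ga'$ of $\mathcal C$ with no other element between them. By Peano's Theorem there is a solution $\tilde\ga$ through a point strictly between their graphs. The maximum and the minimum of two solutions are solutions. So $\min\{\ga',\max\{\ga,\tilde\ga\}\}$ could be added to $\mathcal C$, contradicting its maximality.
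\end{proof}

\begin{remark}
The function $\theta$ in the proof of Theorem~\ref{th:example} is a continuous distributional solution of $\theta_x+(\theta^2/2)_y=-f\,(1+\theta^2)^{3/2}$. By a theorem of Dafermos \cite{D}, it is of class $C^1$ along every solution of $y'=\theta(x,y)$. Hence $\ptl E$ is a union of the horizontal $C^2$ curves $x\mapsto(x,\ga(x,\tau),S(x,\tau))$. The conclusion of the regularity theorem of \cite{GR} thus holds for these minimizers, although their boundaries are not even two-dimensional.
\end{remark}

\end{document}
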